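\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\MO}{MO}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Commutators on sum of squares domains]{Schatten $p$ class commutators on sum of squares domains, and the failure of $L^q$ estimates in finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a polynomial map for which $\Omega=\{|F|<1\}\subset\C^n$ is bounded, and let $P$ be the Bergman projection of $\Omega$. We characterize the Schatten $p$ class membership of the Hankel operator $H_f$ and of the commutator $[M_f,P]$ for all $p>0$. When $p>\frac{2n}{n+1}$, membership can be tested on reproducing kernels. The proof uses no pointwise kernel estimates, and the usual ones cannot hold. Indeed, this class contains smooth pseudoconvex domains of finite type in $\C^3$ on which $P$ is unbounded on $L^q$ for every $q\neq2$, on which a continuous $\db$-closed form has no bounded primitive, and on which $\|[M_f,P]\|$ does not control the mean oscillation of $f$.
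\end{abstract}

\maketitle

\section{Introduction}

Let $\B_N$ be the unit ball of $\C^N$, let $F:\C^n\to\C^N$ be a polynomial map, and assume that
\[
\Omega=\{z\in\C^n:|F(z)|<1\}
\]
is bounded and nonempty. We call $\Omega$ a \emph{sum of squares domain}. It is pseudoconvex, and it is of finite type whenever its boundary is smooth \cite{DiF}. This class contains the ball and the complex ellipsoids with integer exponents. It is also the usual source of examples for finite type phenomena in dimension $n\ge3$.

Let $P$ be the orthogonal projection from $L^2(\Omega,dv)$ onto the Bergman space $L^2_a(\Omega)$, where $dv$ is Lebesgue measure. Write $K$ for the Bergman kernel, $k_z$ for the normalized reproducing kernel at $z$, and $d\tau(z)=K(z,z)\,dv(z)$. For $f\in L^2_{\rm loc}(\Omega)$ and $h\in L^2_a(\Omega)$, put
\[
\|H_fh\|=\inf\{\|fh-g\|:g\in\Hol(\Omega)\}\in[0,\infty].
\]
When this is finite, $H_fh$ denotes the minimizing function $fh-g$. It equals $(I-P)(fh)$ if $fh\in L^2$. As usual, the commutator is $[M_f,P]=H_f-H_{\bar f}^*$, so its singular values are those of $H_f$ together with those of $H_{\bar f}$. The mean oscillation of $f$ is
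\[
\MO(f)(z)=\inf_{c\in\C}\|(f-c)k_z\|.
\]
We write $S_p$ for the Schatten class, and $\|\cdot\|_{S_\infty}$ for the operator norm.

On the ball, $[M_f,P]$ is bounded exactly when $\MO(f)$ is bounded \cite{BBCZ}. It lies in $S_p$ exactly when $\MO(f)\in L^p(d\tau)$, by Zhu \cite{Z1} for $p\ge2$ and by Xia \cite{X} for $\frac{2n}{n+1}<p\le2$. Isralowitz \cite{I} reached the corresponding cut-off on all the standard weighted spaces, and conjectured a local characterization valid for every $p>0$. Pau \cite{P} settled the remaining range. For a single Hankel operator, the model result is Luecking's characterization by local distances to holomorphic functions \cite{Lu2}.

Parts of this theory extend to strongly pseudoconvex domains \cite{Li}, to special finite type domains \cite{KLR}, and to domains of bounded intrinsic geometry \cite{Zi}. In these settings a Bergman ball of unit size resembles a Euclidean ball on which the kernel is essentially constant. No such description is available for finite type domains when $n\ge3$, where the kernel can even have logarithmic asymptotics \cite{He}. Our first result shows that the $S_p$ theory survives without it.

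Let $\varphi_a$ be the involution of $\B_N$ that exchanges $a$ and $0$, and define the \emph{cells}
\[
E(a,s)=\{z\in\Omega:|\varphi_a(F(z))|<s\},\qquad a\in\B_N,\quad 0<s<1.
\]
Fix the small number $r=r(n,N)$ given by Lemma \ref{local}. Let $\{a_j\}$ be a maximal $\frac r2$-separated set in $\B_N$ for the metric $\rho(a,b)=|\varphi_a(b)|$, and put
\[
G_f(a)=\sup_{h\in L^2_a(\Omega),\ \|h\|\le1}\ \inf_{g\in\Hol(E(a,r))}\|fh-g\|_{L^2(E(a,r))}.
\]
On the ball this is comparable to Luecking's local distance.

\begin{thm}\label{main}
Let $\Omega$ be a sum of squares domain and let $f\in L^2_{\rm loc}(\Omega)$.
\begin{enumerate}
\item[(a)] If $0<p\le\infty$, then $\|H_f\|_{S_p}\approx\|\{G_f(a_j)\}\|_{\ell^p}$.
\item[(b)] If $\frac{2n}{n+1}<p\le\infty$, then $\|H_f\|_{S_p}$ is comparable to the norm of the function $z\mapsto\|H_fk_z\|$ in $L^p(\Omega,d\tau)$.
\item[(c)] $H_f$ is compact if and only if $G_f(a_j)\to0$, and if and only if $\|H_fk_z\|\to0$ as $z\to\partial\Omega$.
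\end{enumerate}
The constants depend only on $n$, $N$, $p$ and the degree of $F$. The same statements hold for $[M_f,P]$, with $G_f+G_{\bar f}$ and $\|H_fk_z\|+\|H_{\bar f}k_z\|$ in place of $G_f$ and $\|H_fk_z\|$.
\end{thm}

The cut-off in (b) is already sharp on the ball. There $\|H_fk_z\|+\|H_{\bar f}k_z\|\approx\MO(f)(z)$, so (b) recovers the theorems of Zhu and Xia. In general $\|H_fk_z\|\le\MO(f)(z)$, so the mean oscillation condition is always sufficient. The converse estimate fails, and this is why Theorem \ref{main} takes the form it does.

\begin{thm}\label{mo}
On $\Omega=\{|w|^2+|z_1^2-z_2^3|^2+|z_2|^8<1\}\subset\C^3$ there are functions $0\le f_k\le1$ such that $\|[M_{f_k},P]\|\to0$ while $\inf_k\sup_\Omega\MO(f_k)>0$.
\end{thm}

One would normally approach Theorem \ref{main} by treating $P$ as a singular integral and solving $\db$ with an integral formula. The next result shows that neither method can work on all domains of finite type.

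\begin{thm}\label{lq}
\begin{enumerate}
\item[(a)] Let $M\ge4$ be an integer and let
\[
\Omega=\{|w|^2+|z_1z_2^2|^2+|z_1|^{2M}+|z_2|^{2M}<1\}\subset\C^3 .
\]
Then $P$ is unbounded on $L^q(\Omega)$ for every $q\in(1,\infty)$ other than $2$. If $|1-\frac2q|(M-3)>2$, then one of $[M_{z_1},P]$ and $[M_{\bar z_1},P]$ is also unbounded on $L^q(\Omega)$.
\item[(b)] Let $2<q\le\infty$, and let $M>m\ge4$ be integers such that $(m-2)(1-\frac2q)(1-\frac mM)>1$. On
\[
\Omega=\{|w|^2+|z_1^m-z_2^m|^2+|z_1|^{2M}+|z_2|^{2M}<1\}\subset\C^3
\]
there is a $\db$-closed $(0,1)$-form $\alpha$ with $L^q$ coefficients such that $\db u=\alpha$ has no solution in $L^q(\Omega)$. For $q=\infty$ one may take $m=4$, $M=9$, and $\alpha$ continuous on $\overline\Omega$.
\end{enumerate}
\end{thm}

The domains in Theorems \ref{mo} and \ref{lq} have smooth real algebraic boundary, because a weighted Euler field is transversal to it. They are therefore pseudoconvex of finite type.

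The projection $P$ is bounded on all $L^q$, $1<q<\infty$, on strongly pseudoconvex domains \cite{PS}, on finite type domains in $\C^2$ \cite{NRSW}, and on convex finite type domains \cite{MS}; see the survey \cite{Ze}. Sup-norm estimates for $\db$ hold in the same classes; see \cite{FK,DFF}. The counterexamples to these estimates on smooth pseudoconvex domains that we know of \cite{BS,Si,Be,FS} are of infinite type. Whether finite type suffices is a long-standing question in both cases, and Theorem \ref{lq} answers it negatively in the lowest possible dimension.

We add two cautions. First, we know of no earlier appearance of these examples, but they are elementary and may have been noticed by others. Second, part (b) is incompatible with the result of \cite{GSS}, which, as we recall it, asserts sup-norm estimates on all bounded pseudoconvex domains in $\C^3$ with real analytic boundary. We have not traced the discrepancy. The proof of (b) is short and independent of the rest of the paper.

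The paper is arranged as follows. Section 2 describes the cells and the $L^2$ estimates that we need, and Section 3 discretizes $H_f$. Section 4 contains the lemmas that replace kernel estimates. Theorems \ref{main}, \ref{mo} and \ref{lq} are proved in Sections 5, 6 and 7.

The difficulty in Theorem \ref{main} is that the cells have no uniform shape. They may branch into several long thin horns, and no single function need generate the holomorphic functions on them. We use Skoda's division theorem to show that global functions generate local ones with uniform bounds. We then use the $L^2$ proof of the Bernstein--Walsh theorem to show that each cell carries, in effect, boundedly many functions. The gluing in Section 3 and the off-diagonal argument in Section 5 follow Luecking \cite{Lu1,Lu2}; the latter is also the scheme of \cite{I,P}. The device in Section 7 of testing on one character of a torus is familiar from non-smooth Reinhardt domains \cite{EM}.

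\section{The cells}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $f$ and of the point $a$. The norm of $L^2(U)$ is denoted by $\|\cdot\|_U$, and $\zeta\cdot a=\sum\zeta_i\bar a_i$.

The following facts about the ball are in \cite[Chapters 1 and 2]{Z2}. We have
\begin{equation}\label{mob}
1-\rho(\zeta,a)^2=\frac{(1-|a|^2)(1-|\zeta|^2)}{|1-\zeta\cdot a|^2},\qquad
u_a(\zeta):=\frac{1-|a|^2}{1-\zeta\cdot a}=1-\varphi_a(\zeta)\cdot a .
\end{equation}
If $\rho(a,b)\le R<1$, then
\begin{equation}\label{comp}
1-|a|^2\approx1-|b|^2,\qquad |1-\zeta\cdot a|\approx|1-\zeta\cdot b|\quad(\zeta\in\B_N),
\end{equation}
with constants depending on $R$. The balls of radius $r/2$ about the $a_j$ cover $\B_N$, and those of any fixed radius $R<1$ have bounded overlap. Comparing the sum below with an integral by \eqref{comp}, and using the Forelli--Rudin estimate, we get
\begin{equation}\label{FR}
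\sup_{\zeta\in\B_N}\sum_j|u_{a_j}(\zeta)|^L\big(1-\rho(\zeta,a_j)^2\big)^\sigma<\infty\qquad(L>N,\ \sigma>0).
\end{equation}

Put $\Phi_a=\varphi_a\circ F$ and $\psi_a=-\log(1-|\Phi_a|^2)$. The map $F:\Omega\to\B_N$ is proper, so each cell is a relatively compact pseudoconvex open subset of $\Omega$. By \eqref{mob}, the form $\omega=i\partial\db\psi_a$ does not depend on $a$. Differentiating gives
\begin{equation}\label{omega}
\omega=\frac{i\partial\db|\Phi_a|^2}{1-|\Phi_a|^2}+i\partial\psi_a\wedge\db\psi_a .
\end{equation}
For a $(0,1)$-form $\alpha$ and a $(1,1)$-form $\Theta\ge0$, let $|\alpha|^2_\Theta$ be the least function $H$ with $i\bar\alpha\wedge\alpha\le H\Theta$. By \eqref{omega}, $|\db(\chi\circ\Phi_a)|_\omega\le|\db\chi|\circ\Phi_a$ for every smooth $\chi$ on $\B_N$.

We quote three results. Part (a) is H\"ormander's estimate. Part (b) is the estimate of Donnelly--Fefferman \cite{DoF} and Berndtsson, which applies because $\omega\ge i\partial\psi_a\wedge\db\psi_a$. Both are stated in this form in \cite{Bl}. Part (c) is a case of Skoda's division theorem \cite{Sk}.

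\begin{lem}\label{dbar}
Let $U\subset\C^n$ be open and pseudoconvex, let $\theta$ be plurisubharmonic on $U$, and let $\alpha$ be a smooth $\db$-closed $(0,1)$-form on $U$.
\begin{enumerate}
\item[(a)] If $\theta$ is smooth, then $\db u=\alpha$ has a solution with $\int|u|^2e^{-\theta}\le\int|\alpha|^2_{i\partial\db\theta}\,e^{-\theta}$, provided the right side is finite.
\item[(b)] If $U=\Omega$ and $0\le\beta<1$, then under the same proviso there is a solution with
\[
\int|u|^2e^{\beta\psi_a-\theta}\le\frac4{(1-\beta)^2}\int|\alpha|_\omega^2\,e^{\beta\psi_a-\theta}.
\]
\item[(c)] If $\Phi:U\to\C^N$ and $h:U\to\C$ are holomorphic and $J=\int|h|^2|\Phi|^{-2n-4}<\infty$, then $h=\sum\Phi_ih_i$ with $h_i$ holomorphic and $\sum\int|h_i|^2|\Phi|^{-2n-2}\le(n+1)J$.
\end{enumerate}
\end{lem}

The next lemma is due to Berndtsson and Charpentier \cite{BC}. We include the proof in order to record the constant.

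\begin{lem}\label{wP}
If $0<\beta<1$ and $y\in L^2(\Omega)$, then $\int|Py|^2e^{\beta\psi_a}\le(1-\beta)^{-1}\int|y|^2e^{\beta\psi_a}$.
\end{lem}

\begin{proof}
For $t<1$, the function $\theta=-\beta\log(1-t|\Phi_a|^2)$ is bounded and satisfies $|\db\theta|^2_{i\partial\db\theta}\le\beta$. Let $Q$ be the projection onto $L^2_a(\Omega)$ in $L^2(e^{-\theta})$, and take all norms in that space. Since $y-Py\perp L^2_a(\Omega)$ in $L^2(dv)$, we have $Q(e^\theta Py)=Q(e^\theta y)$. The function $(I-Q)(e^\theta Py)$ is the minimal solution of $\db u=e^\theta Py\,\db\theta$. By Lemma \ref{dbar}(a), its squared norm is at most $\beta\|e^\theta Py\|^2$. Hence $(1-\beta)\|e^\theta Py\|^2\le\|e^\theta y\|^2$. Now let $t\uparrow1$.
\end{proof}

\section{Discretization of $H_f$}

Write $E_j=E(a_j,r)$, $E_j^+=E(a_j,\frac12)$ and $G_j=G_f(a_j)$. For $h\in L^2_a(E_j^+)$, let $\nu_j(h)$ be the distance in $L^2(E_j)$ from $fh$ to $L^2_a(E_j)$. This is a continuous Hilbertian seminorm, because $E_j\Subset E_j^+$. In particular, $G_j=\sup\{\nu_j(h):h\in L^2_a(\Omega),\ \|h\|\le1\}$ is finite.

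\begin{lem}\label{disc}
For every $h\in L^2_a(\Omega)$ we have $\|H_fh\|^2\approx\sum_j\nu_j(h)^2$.
\end{lem}

\begin{proof}
If $g\in\Hol(\Omega)$, then bounded overlap gives $\sum\nu_j(h)^2\lesssim\|fh-g\|^2$.

For the converse, choose $\chi\in C_c^\infty(r\B_N)$ with $\chi\ge0$ and $\chi=1$ on $\frac r2\B_N$. Put $\chi_j=\chi\circ\Phi_{a_j}/\sum_l\chi\circ\Phi_{a_l}$. These functions form a partition of unity with $\operatorname{supp}\chi_j\subset E_j$ and $|\db\chi_j|_\omega\lesssim1$. Let $h_j\in L^2_a(E_j)$ realize the distance $\nu_j(h)$, and let $y=\sum\chi_jh_j$. Then
\[
fh-y=\sum\chi_j(fh-h_j),\qquad \db y=\sum(h_j-fh)\,\db\chi_j .
\]
So both $\|fh-y\|^2$ and $\int|\db y|^2_\omega$ are $\lesssim\sum\nu_j(h)^2$. If this sum is finite, Lemma \ref{dbar}(b) with $\beta=0$ and $\theta=0$ gives $u$ with $\db u=\db y$ and $\|u\|^2\lesssim\sum\nu_j(h)^2$. The function $y-u$ is holomorphic, and $\|fh-(y-u)\|^2\lesssim\sum\nu_j(h)^2$.
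\end{proof}

\section{Key lemmas}

Call a continuous seminorm $\nu$ on $L^2_a(E(a,\frac12))$ \emph{local at $a$} if
\[
\nu(uh)\le\Big(\sup_{E(a,r)}|u|\Big)\nu(h)
\]
for every bounded holomorphic function $u$ on $E(a,\frac12)$. For example, $\nu_j$ is local at $a_j$.

\begin{lem}\label{local}
There are $r\in(0,\frac14]$ and $R_0<1$, depending only on $n$ and $N$, with the following property. Let $\nu$ be local at $a$, and let $G=\sup\{\nu(g):g\in L^2_a(\Omega),\ \|g\|\le1\}$. Then:
\begin{enumerate}
\item[(a)] $\nu(h)\lesssim G\,\|h\|_{E(a,1/2)}$ for all $h\in L^2_a(E(a,\frac12))$;
\item[(b)] there is $g\in L^2_a(\Omega)$ with $\int|g|^2e^{\psi_a/2}\le1$ and $\nu(g)\gtrsim G$;
\item[(c)] $G^2\lesssim\int_{E(a,R_0)}\nu(k_z)^2\,d\tau(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $E=E(a,\frac12)$ and $\Phi=\Phi_a$, and let $h\in L^2_a(E)$ have norm one. Fix $\chi\in C_c^\infty(\frac12\B_N)$ with $0\le\chi\le1$ and $\chi=1$ on $\frac14\B_N$. Apply Lemma \ref{dbar}(b) to $\alpha=h\,\db(\chi\circ\Phi)$, with $\beta=\frac12$ and $\theta=(2n+4)\log|\Phi|$. Since $\frac14\le|\Phi|\le\frac12$ on the support of $\alpha$, we obtain a solution $u$ with
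\[
\int_\Omega|u|^2|\Phi|^{-2n-4}e^{\psi_a/2}\lesssim1 .
\]
The function $g=(\chi\circ\Phi)h-u$ is holomorphic on $\Omega$. On $E$ we have $h-g=(1-\chi\circ\Phi)h+u$, so $\int_E|h-g|^2|\Phi|^{-2n-4}\lesssim1$. By Lemma \ref{dbar}(c),
\begin{equation}\label{div}
h=g+\sum_{i=1}^N\Phi_ih_i\ \text{ on }E,\qquad\int_\Omega|g|^2e^{\psi_a/2}\le C_0^2,\qquad\|h_i\|_E\le C_0,
\end{equation}
where $C_0=C_0(n,N)\ge2$. We set $r=(2NC_0)^{-1}$.

Let $\|\nu\|<\infty$ be the norm of $\nu$ on $L^2_a(E)$. Let $S$ be the supremum of $\nu(g)$ over all $g\in L^2_a(\Omega)$ with $\int|g|^2e^{\psi_a/2}\le1$. Clearly $S\le G\le\|\nu\|$. Since $|\Phi_i|<r$ on $E(a,r)$, \eqref{div} gives
\[
\|\nu\|\le C_0S+NrC_0\|\nu\|=C_0S+\tfrac12\|\nu\| .
\]
Thus $\|\nu\|\le2C_0S$, which proves (a) and (b).

For (c), take $g$ as in (b) with $\nu(g)\ge G/(4C_0)$. Choose $R_0$ so that $(1-R_0^2)^{1/4}\le(8C_0)^{-1}$, and let $U=E(a,R_0)$. Then $\|g\|_{\Omega\setminus U}\le(8C_0)^{-1}$, so $\nu(P(1_Ug))\ge G/(8C_0)$. On the other hand,
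\[
P(1_Ug)=\int_Ug(z)K(z,z)^{1/2}k_z\,dv(z).
\]
By the Cauchy--Schwarz inequality, $\nu(P(1_Ug))^2\le\int_U\nu(k_z)^2\,d\tau$.
\end{proof}

\begin{lem}\label{decay}
If $0<\beta<1$, then $\int_\Omega|k_z|^2e^{\beta\psi_{F(z)}}\,dv\le C_\beta$ for all $z\in\Omega$.
\end{lem}

\begin{proof}
Let $a=F(z)$. Let $y$ be the reproducing kernel of $L^2_a(E(a,\frac12))$ at $z$, extended by zero, so that $Py=K(\cdot,z)$. The seminorm $h\mapsto|h(z)|$ is local at $a$, so Lemma \ref{local}(a) gives $\|y\|^2\lesssim K(z,z)$. Since $\psi_a$ is bounded by a universal constant on the support of $y$, Lemma \ref{wP} finishes the proof.
\end{proof}

The next lemma is the only place in the proof of Theorem \ref{main} where we use that $F$ is a polynomial.

\begin{lem}\label{width}
Let $R_{a,\varepsilon}:L^2_a(\Omega)\to L^2(E(a,1-\varepsilon))$ be the restriction map, where $0<\varepsilon\le\frac12$. Then $\|R_{a,1/2}\|_{S_p}\lesssim1$ for every $p>0$, and
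\begin{equation}\label{growth}
\tau(E(a,1-\varepsilon))=\|R_{a,\varepsilon}\|_{S_2}^2\lesssim\varepsilon^{-n}\log^n(2/\varepsilon).
\end{equation}
\end{lem}

\begin{proof}
Let $\kappa$ be the degree of $F$. Write $\Phi_a=\Lambda/D$, where $D=1-F\cdot a$ and $(D,\Lambda)$ is an invertible linear image of $(1,F)$. For an integer $m\ge1$, the function
\[
\theta=m\log(|D|^2+|\Lambda|^2)
\]
is smooth and plurisubharmonic on all of $\C^n$. On $\Omega$ we have $e^\theta=|D|^{2m}(1+|\Phi_a|^2)^m$, and therefore $i\partial\db\theta\ge\frac14i\partial\db|\Phi_a|^2$.

Put $s=1-\varepsilon$ and $s'=1-\frac23\varepsilon$. Choose $\chi\in C_c^\infty(\B_N)$ with $\chi=1$ on $s'\B_N$ and $|\db\chi|\lesssim\varepsilon^{-1}$. Let $h\in L^2_a(\Omega)$ have norm one, and extend $y=D^m(\chi\circ\Phi_a)h$ by zero. Lemma \ref{dbar}(a) on $\C^n$ gives $u$ with $\db u=\db y$ and
\[
\int_{\C^n}|u|^2e^{-\theta}\lesssim\varepsilon^{-2}(1+s'^2)^{-m}.
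\]
The entire function $Q=y-u$ lies in $L^2(e^{-\theta})$, and $e^\theta=O(|z|^{2\kappa m})$ at infinity. Hence $Q$ is a polynomial of degree at most $\kappa m$. On $E(a,s)$ we have $h-Q/D^m=u/D^m$, so
\[
\|h-Q/D^m\|^2_{E(a,s)}\lesssim\varepsilon^{-2}\Big(\frac{1+s^2}{1+s'^2}\Big)^m\le\varepsilon^{-2}e^{-m\varepsilon/6}.
\]
The functions $Q/D^m$ range over a space of dimension at most $(\kappa m+1)^n$. It follows that the singular values of $R_{a,\varepsilon}$ satisfy
\[
s_l(R_{a,\varepsilon})\lesssim\varepsilon^{-1}e^{-m\varepsilon/12}\qquad\text{for }l>(\kappa m+1)^n .
\]
Taking $\varepsilon=\frac12$ gives the first assertion. For \eqref{growth}, use this bound when $m\ge C\varepsilon^{-1}\log(2/\varepsilon)$ with $C$ large, and use $s_l\le1$ for the remaining indices.
\end{proof}

\section{Proof of Theorem \ref{main}}

\textbf{Sufficiency in (a).} Suppose that $\sup G_j<\infty$, and let $W=\sum G_j^2\,1_{E_j^+}$. By Lemmas \ref{disc} and \ref{local}(a),
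\begin{equation}\label{W}
\|H_fh\|^2\lesssim\int W|h|^2\,dv=\langle T_Wh,h\rangle,\qquad T_W=\sum_jG_j^2R_j^*R_j,
\end{equation}
where $R_j=R_{a_j,1/2}$. By bounded overlap, $\|T_W\|\lesssim\sup G_j^2$, and $T_W$ is compact if $G_j\to0$. For $p\le2$, the $\frac p2$-triangle inequality and Lemma \ref{width} give
\[
\tr T_W^{p/2}\le\sum G_j^p\|R_j\|^p_{S_p}\lesssim\sum G_j^p .
\]
For $2\le p<\infty$, apply Jensen's inequality to each eigenfunction of $T_W$ and use \eqref{growth}. This gives $\tr T_W^{p/2}\le\int W^{p/2}d\tau\lesssim\sum G_j^p$. In both cases $\|H_f\|_{S_p}^p\lesssim\sum G_j^p$.

\medskip
\textbf{Necessity in (a).} Since $G_j\le\|H_f\|$, we may assume that $p<\infty$ and that $H_f$ is bounded. Discard the indices with $G_j=0$. Fix an integer $L>N$ with $Lp>N$. Let $g_j$ be given by Lemma \ref{local}(b) for the seminorm $\nu_j$, and put
\[
e_j=(u_{a_j}\circ F)^Lg_j .
\]
By \eqref{mob}, $|u_{a_j}\circ F|\ge\frac12$ on $E_j^+$. Since $\nu_j$ is local, it follows that $\nu_j(e_j)\gtrsim G_j$. The Cauchy--Schwarz inequality and \eqref{FR} give
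\[
\Big|\sum c_je_j\Big|^2\le\Big(\sum|c_j|^2|g_j|^2e^{\psi_{a_j}/2}\Big)\sum|u_{a_j}\circ F|^{2L}e^{-\psi_{a_j}/2}\lesssim\sum|c_j|^2|g_j|^2e^{\psi_{a_j}/2}.
\]
So the map $X:\ell^2\to L^2_a(\Omega)$, $X(c)=\sum c_je_j$, is bounded.

Choose unit vectors $y_j\in L^2(E_j)\ominus L^2_a(E_j)$ with $\langle fe_j,y_j\rangle=\nu_j(e_j)$, and extend them by zero. The map $Y(c)=\sum c_jy_j$ is bounded, by bounded overlap. The operator $A=Y^*H_fX$ therefore satisfies $\|A\|_{S_p}\lesssim\|H_f\|_{S_p}$. Its entries are $A_{lj}=\langle fe_j,y_l\rangle$, so $A_{jj}\gtrsim G_j$. If $p\ge1$, the $\ell^p$ norm of the diagonal is at most $\|A\|_{S_p}$, and we are done.

Let $p<1$, and write $\rho_{jl}=\rho(a_j,a_l)$. By Lemma \ref{local}(a) and \eqref{comp},
\[
|A_{lj}|\le\nu_l(e_j)\lesssim G_l\|e_j\|_{E_l^+}\lesssim G_l\,|u_{a_j}(a_l)|^L(1-\rho_{jl}^2)^{1/4}.
\]
Let $J$ be a finite set of indices with $\rho_{jl}>R$ for all distinct $j,l\in J$. By \eqref{FR} with $\sigma=p/8$,
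\[
\sum_{j,l\in J,\ j\ne l}|A_{lj}|^p\lesssim(1-R^2)^{p/8}\sum_{l\in J}G_l^p,
\]
with a constant independent of $R$. Apply the $p$-triangle inequality to the compression of $A$ to $\ell^2(J)$, treating each off-diagonal entry as a rank one operator. We get
\[
\sum_{j\in J}G_j^p\le C\|H_f\|_{S_p}^p+C(1-R^2)^{p/8}\sum_{j\in J}G_j^p .
\]
Fix $R$ so close to $1$ that the last term can be absorbed. The set $\{a_j\}$ is a union of boundedly many subsets with separation greater than $R$, so $\sum G_j^p\lesssim\|H_f\|^p_{S_p}$.

\medskip
\textbf{Proof of (b).} Lemma \ref{local}(c) gives
\begin{equation}\label{rkt}
G_j^2\lesssim\int_{E(a_j,R_0)}\|H_fk_z\|^2\,d\tau(z),
\end{equation}
and $\tau(E(a_j,R_0))\lesssim1$ by \eqref{growth}. This settles the case $p=\infty$. For $2\le p<\infty$, H\"older's inequality, bounded overlap and (a) give $\|H_f\|^p_{S_p}\lesssim\int\|H_fk_z\|^pd\tau$. The reverse inequality follows from Jensen's inequality and the formula $\tr B=\int\langle Bk_z,k_z\rangle\,d\tau$ for $B\ge0$.

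Now let $p<2$. Define positive operators by $\langle B_Jh,h\rangle=\sum_{j\le J}\nu_j(h)^2$. By Jensen's inequality and Lemma \ref{disc},
\[
\tr B_J^{p/2}\le\int\langle B_Jk_z,k_z\rangle^{p/2}d\tau\lesssim\int\|H_fk_z\|^pd\tau .
\]
Letting $J\to\infty$ and using Lemma \ref{disc} again, we obtain $\|H_f\|_{S_p}^p\lesssim\int\|H_fk_z\|^pd\tau$.

For the reverse inequality, put $m_j(z)=\|k_z\|^2_{E_j^+}$. By \eqref{W}, $\|H_fk_z\|^p\lesssim\sum G_j^p\,m_j(z)^{p/2}$. In view of (a), it is enough to show that $\int m_j^{p/2}d\tau\lesssim1$. Since $p>\frac{2n}{n+1}$, we can choose $\beta<1$ with $\lambda:=\beta p/(2-p)>n$. By \eqref{comp} and Lemmas \ref{decay} and \ref{width},
\[
\int m_je^{\beta\psi_{a_j}}d\tau=\int_{E_j^+}\int_\Omega|K(z,w)|^2e^{\beta\psi_{a_j}(z)}\,dv(z)\,dv(w)\lesssim\tau(E_j^+)\lesssim1 .
\]
Summing \eqref{growth} over $\varepsilon=2^{-l}$ gives $\int e^{-\lambda\psi_{a_j}}d\tau\lesssim1$. H\"older's inequality now yields
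\[
\int m_j^{p/2}d\tau\le\Big(\int m_je^{\beta\psi_{a_j}}d\tau\Big)^{p/2}\Big(\int e^{-\lambda\psi_{a_j}}d\tau\Big)^{1-p/2}\lesssim1 .
\]

\medskip
\textbf{Proof of (c).} If $G_j\to0$, then $H_f$ is compact by \eqref{W}. Suppose that $H_f$ is compact. The vectors $e_j$ tend weakly to zero because $X$ is bounded, so $G_j\lesssim\|H_fe_j\|\to0$. By Lemma \ref{decay}, $k_z\to0$ weakly as $z\to\partial\Omega$, so also $\|H_fk_z\|\to0$. Finally, this last condition implies $G_j\to0$ by \eqref{rkt}.

The statements about $[M_f,P]$ follow by applying the above to $f$ and $\bar f$. \qed

\section{Proof of Theorem \ref{mo}}

Write $\zeta=z_2$ and $\xi=z_1^2-z_2^3$, so that $F=(w,\xi,\zeta^4)$. The coordinates $(w,\xi,\zeta)$ exhibit $\Omega$ as a branched double cover of $\Omega'=\{|w|^2+|\xi|^2+|\zeta|^8<1\}$. Each $h\in\Hol(\Omega)$ has the form $g_0+z_1g_1$ with $g_0,g_1\in\Hol(\Omega')$. If $U$ is the preimage of $U'\subset\Omega'$, then
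\begin{equation}\label{cover}
\|h\|_U^2=\frac12\int_{U'}\Big(\frac{|g_0|^2}{|\xi+\zeta^3|}+|g_1|^2\Big)dv .
\end{equation}

Let $\delta>0$ be small and let $a=(\sqrt{1-\delta},0,0)$. For fixed $R<1$, the formula for $\varphi_a$ shows that $E(a,R)$ lies between two sets of the form
\begin{equation}\label{box}
\{|w-\sqrt{1-\delta}|<c\delta,\ \ |\xi|<c\delta^{1/2},\ \ |\zeta|<c\delta^{1/8}\},
\end{equation}
with constants $c$ depending only on $R$. Put $s=\delta^{1/7}$, and let $f_0$ be the indicator function of $\{|\zeta|>s\}$.

We first claim that, with $h_0=g_0(w,\xi,0)$ and $R$ fixed,
\begin{equation}\label{split}
\|f_0h-(h-h_0)\|_{E(a,R)}\le o(1)\|h\|\qquad(\delta\to0),
\end{equation}
uniformly in $h\in L^2_a(\Omega)$. Fix a pair $(w,\xi)$ with $\xi\neq0$ that occurs in $E(a,R)$. The corresponding slice of $\Omega'$ is a disc $|\zeta|<\lambda$ with $\lambda\approx\delta^{1/8}$, and $|\xi|^{1/3}\lesssim\delta^{1/6}\ll s\ll\lambda$. Let $I$ be the integral over this disc of the integrand in \eqref{cover}.

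The sub-mean value inequality on $|\zeta|<|\xi|^{1/3}$ gives $|h_0|^2\lesssim\delta^{1/6}I$. Hence
\[
\int_{|\zeta|>s}\frac{|h_0|^2}{|\xi+\zeta^3|}\lesssim\frac{\delta^{1/6}}{s}\,I .
\]
On the whole disc we have $\int|g_0|^2\lesssim\lambda^3I$. So for $|\zeta|<s$, Cauchy's estimates give $|g_0-h_0|^2\lesssim|\zeta|^2I/\lambda$ and $|g_1|^2\lesssim I/\lambda^2$. Hence
\[
\int_{|\zeta|<s}\Big(\frac{|g_0-h_0|^2}{|\xi+\zeta^3|}+|g_1|^2\Big)\lesssim\frac s\lambda\,I .
\]
The function in \eqref{split} equals $h_0$ where $|\zeta|>s$ and equals $h_0-h$ elsewhere. Integrating the two bounds in $(w,\xi)$ proves the claim.

Next we localize $f_0$. Let $d=\tanh^{-1}\rho$ be the Bergman distance on $\B_N$. For $T\ge1$, put
\[
\eta(b)=\min\{1,\max\{0,2-d(b,a)/T\}\},\qquad f=(\eta\circ F)f_0 .
\]
On $E_j$ we have $|\eta\circ F-\eta(a_j)|\lesssim1/T$, so $G_f(a_j)\le\eta(a_j)G_{f_0}(a_j)+C/T$. If $\eta(a_j)\ne0$, then $E_j\subset E(a,\tanh(2T+1))$, and \eqref{split} applies on $E_j$. Since $f$ is real, Theorem \ref{main}(a) gives
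\begin{equation}\label{small}
\limsup_{\delta\to0}\|[M_f,P]\|\lesssim1/T .
\end{equation}

It remains to bound the mean oscillation from below. Let $t(z)=\|f_0k_z\|^2$, so that $\MO(f_0)^2=t(1-t)$. By \eqref{cover} and \eqref{box},
\[
\|f_0\zeta\|^2_{E(a,r)}\approx\|\zeta\|^2_{E(a,1/2)}\approx\delta^{3+1/8},\qquad
\|1-f_0\|^2_{E(a,r)}\approx\|1\|^2_{E(a,1/2)}\approx\delta^{3-1/6}.
\]
The seminorms $\|f_0h\|_{E(a,r)}$ and $\|(1-f_0)h\|_{E(a,r)}$ are local at $a$. Lemma \ref{local}(a), (c) and \eqref{growth} therefore give $c_1\in(0,\frac12]$, independent of $\delta$, such that $t\ge c_1$ at some point of $E(a,R_0)$ and $1-t\ge c_1$ at some point of $E(a,R_0)$.

This cell is connected, since the maps $(z_1,z_2)\mapsto(x^3z_1,x^2z_2)$, $0\le x\le1$, retract it onto a disc. So it contains a point $z$ with $c_1\le t(z)\le1-c_1$, and there $\MO(f_0)(z)^2\ge c_1/2$. By Lemma \ref{decay}, $\|(f-f_0)k_z\|\to0$ as $T\to\infty$, uniformly in $\delta$. Thus $\MO(f)(z)\ge\frac12\sqrt{c_1}$ for all large $T$. Together with \eqref{small}, this proves the theorem. \qed

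\section{The case $q\ne2$}

Both domains in Theorem \ref{lq} have the form $\{|w|^2+\varrho(z)<1\}$ with $z\in\C^2$. For $q<\infty$ and large integers $k$, integration in $w$ gives
\begin{equation}\label{mode}
\|g(z)w^k\|_q^q\approx k^{-1}\int_{\varrho<1}|g|^q(1-\varrho)^{qk/2+1}\,dv(z).
\end{equation}
In this section the constants are independent of $k$, and $\ell=k^{-1/(2M)}$.

\medskip
\textbf{Proof of Theorem \ref{lq}(a).} By duality we may assume that $q<2$. Let $q'$ be the conjugate exponent, let $e=z_2w^k$, and let $y=|e|^{q'-2}e$. The domain is a complete Reinhardt domain, and $y$ transforms under the torus by the same character as $e$. Hence
\[
Py=\|e\|_{q'}^{q'}\|e\|_2^{-2}\,e,\qquad P(\bar z_1y)=0 .
\]
Since $\|y\|_q=\|e\|_{q'}^{q'-1}$, the $L^q$ norms of $P$ and of $[M_{\bar z_1},P]$ are at least
\begin{equation}\label{ratio}
\|z_1^be\|_q\,\|e\|_{q'}\,\|e\|_2^{-2},
\end{equation}
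with $b=0$ and $b=1$ respectively.

Use $1-\varrho\le e^{-|z_1z_2^2|^2}$ in \eqref{mode} and integrate first in $z_1$. This gives
\[
\|e\|_2^2\lesssim k^{-1}\int_{|z_2|<1}|z_2|^2\min\{1,k^{-1}|z_2|^{-4}\}\lesssim k^{-2}\log k .
\]
For the lower bounds, let $\sigma=k^{-1/4}\ell^{-1/2}$, which is at most $\ell$. If $\sigma\le r_2\le\ell$ and $r_1=k^{-1/2}r_2^{-2}$, then $r_1\le\ell$, and $\varrho\le3/k$ on the bidisc with radii $r_1,r_2$. By \eqref{mode}, for each fixed exponent $x$,
\[
\|z_1^be\|_x^x\gtrsim k^{-1}r_1^{bx+2}r_2^{x+2}=k^{-2}r_1^{bx}r_2^{x-2}.
\]
For the exponent $q$ take $r_2=\sigma$, so that $r_1=\ell$. For the exponent $q'$ take $r_2=\ell$. Then \eqref{ratio} is at least a constant times
\[
\frac{\ell^b(\ell/\sigma)^{2/q-1}}{\log k}=\frac{k^\gamma}{\log k},\qquad\gamma=\frac{(2/q-1)(M-3)-2b}{4M}.
\]
Under the hypotheses we have $\gamma>0$, so this tends to infinity with $k$. \qed

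\medskip
\textbf{Proof of Theorem \ref{lq}(b).} Let $d=m-2$ and $\sigma=k^{-1/(2m)}$. Choose $\chi\in C_c^\infty(\C)$ equal to $1$ near $1$ and equal to $0$ near the other $m$-th roots of unity. Put
\[
u_0(z)=z_1^d\,\chi(z_2/z_1),\qquad\alpha_k=\db(w^ku_0)=w^k\,\db u_0,
\]
where $u_0=0$ on $\{z_1=0\}$. The function $u_0$ is of class $C^1$ on $\C^2$, and $|\db u_0|\lesssim|z|^{d-1}$. On the support of $\db u_0$ the quotient $z_2/z_1$ stays in a compact set free of $m$-th roots of unity, so $\varrho\gtrsim|z|^{2m}$ there. By \eqref{mode}, or by $|w|^k\le e^{-k\varrho/2}$ if $q=\infty$,
\begin{equation}\label{alpha}
\|\alpha_k\|_q\lesssim k^{-1/q}\sigma^{d-1+4/q}.
\end{equation}

Let $u\in L^q$ solve $\db u=\alpha_k$, so that $u-w^ku_0$ is holomorphic. The domain is star-shaped and invariant under $(z,w)\mapsto(e^{is}z,e^{it}w)$. Average $u$ over this action against $e^{-ids-ikt}$. This does not increase the norm, and it replaces $u$ by
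\[
w^k(u_0+Q),
\]
where $Q(z)$ is a homogeneous holomorphic polynomial of degree $d$. Since $d=m-2$, we have $\sum_{a^m=1}aQ(1,a)=0$. Hence $\sum_{a^m=1}a\,(\chi(a)+Q(1,a))=1$, and some $m$-th root of unity $a$ satisfies
\[
|\chi(a)+Q(1,a)|\ge1/m .
\]

Consider the points $z=(x,x\zeta)$ with $\ell/2<|x|<\ell$ and $|\zeta-a|<(\sigma/\ell)^m$. At these points $\varrho\lesssim1/k$, and for large $k$ we have $u_0+Q=x^d(\chi(a)+Q(1,\zeta))$. Apply \eqref{mode} and the sub-mean value inequality in $\zeta$; if $q=\infty$, simply evaluate at $\zeta=a$. We obtain
\[
\|u\|_q\gtrsim k^{-1/q}\,\ell^{d+4/q}(\sigma/\ell)^{2m/q}.
\]
Dividing by \eqref{alpha} gives
\[
\frac{\|u\|_q}{\|\alpha_k\|_q}\gtrsim\sigma\Big(\frac\ell\sigma\Big)^{d(1-2/q)}=k^\gamma,\qquad\gamma=\frac{d(1-2/q)(1-m/M)-1}{2m}>0 .
\]

Now let $\mathcal X$ be the Banach space of $\db$-closed $(0,1)$-forms with coefficients in $L^q(\Omega)$, or in $C(\overline\Omega)$ if $q=\infty$. Suppose that every $\alpha\in\mathcal X$ had a solution in $L^q$. By the closed graph theorem, the solution map from $\mathcal X$ to $L^q/(L^q\cap\Hol(\Omega))$ would be bounded. This contradicts the last estimate. \qed

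\medskip
We end with what has not been proved. Theorem \ref{main} does not cover every domain of finite type, since the cells and the functions $\psi_a$ come from the map $F$. We conjecture that part (b) holds, at least for $p\ge2$, on every smooth bounded pseudoconvex domain of finite type. By Theorems \ref{mo} and \ref{lq}, a proof could use neither a comparison of the commutator norm with the mean oscillation nor a Calder\'on--Zygmund theory for $P$. We also do not know whether the cut-off $\frac{2n}{n+1+\gamma}$ of \cite{I} persists for the weights $(1-|F|^2)^\gamma$ with $\gamma>0$.

\end{document}
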